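\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thrm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{defin}{Definition}

\title{Approximate Sorting and the Depth of Comparator Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the leading constant in the depth of comparator networks that sort or select approximately. The guarantees hold for every key on every input. Placing each of $n$ keys within a factor $1\pm\epsilon$ of its rank requires depth $(\gamma+o(1))\log_2 n$, where $\gamma=1/\log_2(4/3)=2.409\ldots$, and this depth suffices. So the lower bound that Yao proved for sorting in 1980 is the true answer once a small relative error is allowed. With additive error $\epsilon n$ the constant is $2$. We also find the constant for collecting the $t=n^{\alpha}$ largest keys on $(1+\epsilon)t$ wires, for every $\alpha$. It is not monotone in $\alpha$. The constructions repeat a tournament in which the members of any small set of keys can be compared with one another only about once per key.
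\end{abstract}

\section{Introduction}

A comparator network rearranges $n$ keys by a schedule of pairwise comparisons that is fixed in advance. Its depth is the number of parallel steps. Ajtai, Koml\'os, and Szemer\'edi (1983) showed that depth $O(\log n)$ suffices for sorting, but the leading constant is unknown.\footnote{All logarithms are to base two.} Yao (1980) proved that it is at least $2.409$, and Kahale et al.\ (1995) raised this to $3.27$. The smallest published upper bound we know of is $1830$ (Chv\'atal, 1992).

We ask for the constant when positions need only be approximately correct. The relaxation is a mild one. No key may end far from its rank, on any input, so the network must still find every stray key. This is what separates the problem from placing \emph{most} keys well, which takes constant depth.

Our main result is that the optimal depth for sorting with relative error $\epsilon$ is $(\gamma+o(1))\log n$, where $\gamma=1/\log(4/3)$ is Yao's constant. With additive error $\epsilon n$ it is $(2+o(1))\log n$. Neither constant depends on $\epsilon$. Both are special cases of one formula that covers mixtures of relative and additive error.

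Our second result concerns selection. Yao gave a lower bound on the depth needed to select the $t$ largest keys, and showed that it is asymptotically tight for fixed $t$. We show that it is tight for every order of growth of $t$, provided the keys may be delivered to $(1+\epsilon)t$ wires. The hardest case is $t\approx n^{0.803}$.

The lower bounds follow Yao's method, and the contribution is the matching construction. Yao's argument allows a comparison to double the best rank that its losing wire can hold. An ordinary tournament achieves this doubling only while the compared wires depend on disjoint sets of inputs, that is, for $\log n$ steps. We show that the doubling can be kept up, with negligible loss, after every wire depends on every input. We do not determine the constant for exact sorting.

\subsection{Related Literature}

The closest work is Yao (1980), which adapts to depth a weight argument that Alekseev (1969) used for the number of comparators. Kahale et al.\ (1995) improve Yao's bound for exact sorting. Our results show that no such improvement is possible for approximate sorting.

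On the constructive side, the network of Ajtai, Koml\'os, and Szemer\'edi (1983) was simplified and improved by Paterson (1990), Chv\'atal (1992), and Seiferas (2009). We use it only on small groups of wires, where its constant does not affect our leading term. Lemma~\ref{lem:near} follows the idea of Ajtai, Koml\'os, and Szemer\'edi (1992) of building approximate separators from large exact sorters.

Pippenger (1991) and Jimbo and Maruoka (1996) build selection networks by first classifying most keys and then using expanders to collect the few that are misplaced. We follow that plan. Their aim is a small constant in the number of comparators, and they do not obtain an optimal constant for depth. Leighton and Plaxton (1998) use the butterfly tournament to sort most inputs in depth about $7.44\log n$. Our basic component is a randomly wired version of that tournament, analyzed on worst-case inputs. The property of random wirings that we need comes from a standard union bound of the kind introduced by Pinsker (1973).

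\section{Model}

This section defines the two tasks and the quantity that governs both of them.

\subsection{Basic Setup}

There are $n$ \textbf{wires} $[n]=\{1,\ldots,n\}$, each holding one of $n$ distinct keys. The largest key has \textbf{rank} $1$. A \textbf{comparator} $(u,v)$ puts the larger of the keys on wires $u$ and $v$ on wire $u$, and the smaller on wire $v$. We call these its upper and lower outputs. A network of \textbf{depth} $D$ is a sequence of $D$ layers, each consisting of comparators on disjoint pairs of wires.

\begin{defin}
A network \textbf{$(\epsilon,\Delta)$-sorts} if, on every input and for every $r$, the key of rank $r$ ends on a wire $p$ with
$$|p-r|\le \epsilon r+\Delta .$$
It \textbf{$(t,m)$-selects} if, on every input, the $t$ largest keys end on wires in $[m]$. The least depths for these tasks are $S(n,\epsilon,\Delta)$ and $T(n,t,m)$.
\end{defin}

Because the input order is arbitrary, we may renumber the wires of a network after building it.

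\subsection{Weights}

Replacing the $t$ largest keys by ones and the others by zeros commutes with every comparator. We use this correspondence throughout.

The \textbf{weight} $w(v)$ of a wire $v$ is the least number of ones in a zero-one input that puts a one on $v$. Equivalently, it is the best rank that $v$ can hold. If the inputs of a comparator have weights $a$ and $b$, then its upper output has weight $\min(a,b)$ and its lower output has weight at most $a+b$.

Let $N(t)$ be the number of wires whose final weight is at most $t$. Up to renumbering, a network $(t,m)$-selects exactly when $N(t)\le m$.

\subsection{Example}

Take four wires. Apply $(1,2)$ and $(3,4)$, and then $(1,3)$ and $(2,4)$. Wire $1$ ends with the largest key and wire $4$ with the smallest. Each of wires $2$ and $3$ can hold rank $2$ or rank $3$. So the network $(0,1)$-sorts and $(2,3)$-selects.

The final weights are $1,2,2,4$. They equal $2^{\ell}$, where $\ell$ counts the lower outputs on a path from an input to the wire. The butterfly tournament continues this pattern for $\log n$ layers. At that point a typical wire has weight only about $\sqrt n$, and there are no disjoint sets of inputs left to combine.

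\subsection{Interpretation and Discussion}

\textbf{Error:} Relative error demands more precision for the largest keys. With $\Delta=0$, every key of rank less than $1/\epsilon$ must be placed exactly. An additive error $\Delta$ excuses the network from ordering the top $\Delta$ keys among themselves.

\textbf{Randomness:} We use random wirings only to prove existence. Each final network is deterministic and is correct on all inputs.

\textbf{Asymptotics:} The $o(1)$ terms below vanish slowly, and we make no claim about networks of practical size.

\section{Approximate Sorting}

We first define the function that gives the optimal depths, and then state the main theorem.

\subsection{The Depth Curve}

Suppose each layer doubled the weights of half the wires of each weight. After $D$ layers the fraction of wires with weight at most $t$ would be
$$B(D,t)=\mathbb{P}\left[\mathrm{Bin}(D,1/2)\le\log t\right].$$
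The next definition records the depth at which $nB(D,t)$ falls to about $t$, when $t=n^\alpha$. Let $h$ be the binary entropy function, and for $y>0$ with $y\ge 2\alpha$ let
$$F(y,\alpha)=y\,\bigl(1-h(\alpha/y)\bigr).$$

\begin{defin}
For $\alpha\in[0,1]$, the \textbf{depth curve} $Y(\alpha)$ is the unique $y\ge2\alpha$ with $F(y,\alpha)=1-\alpha$.
\end{defin}

The curve rises from $Y(0)=1$ to its maximum $\gamma=1/\log(4/3)$ at $\alpha^*=\gamma/3=0.803\ldots$, and then falls to $Y(1)=2$ (Lemma~\ref{lem:curve}).

\subsection{Main Result}

\begin{thrm}\label{thm:sort}
Let $0<\epsilon\le1$ and $0\le\Delta\le n/2$ depend on $n$, with $\epsilon=n^{-o(1)}$ and $1+\Delta=n^{\beta+o(1)}$ for some $\beta\in[0,1]$. Then
$$S(n,\epsilon,\Delta)=\Bigl(\max_{\beta\le\alpha\le1}Y(\alpha)+o(1)\Bigr)\log n .$$
\end{thrm}

The leading constant is $\gamma$ when $\beta\le\alpha^*$ and is $Y(\beta)$ otherwise. The proof is in Appendix~\ref{app:main}.

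\begin{proof}[Proof Intuition]
No network does substantially better than the binomial benchmark $B(D,t)$, and this gives the lower bound. To attain the benchmark, we give each wire a \textbf{level} and compare only wires of equal level. The upper output keeps the level and the lower output gains one. We want the weight of a wire of level $\ell$ to be nearly $2^{\ell}$.

Follow the ones in a sparse zero-one input. A one gains a level only when it meets another one. In a randomly wired network of bounded depth, small subgraphs have barely more edges than vertices. So any $s$ ones can meet each other barely more than $s$ times. Applying this to the $s_j$ ones that reach level $j$ gives, approximately,
$$s_{j+1}+s_{j+2}+\cdots\le s_j .$$
These inequalities force $s_j$ to decay like $2^{-j}$, which is the rate in the lower bound. The precise statement is our key lemma.

\begin{lemma}\label{lem:round}
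For each integer $\tau\ge1$ there is $K$ with the following property. For every positive multiple $M$ of $2^\tau$, there is a network of depth $\tau$ on $M$ wires, with $M2^{-\tau}\binom{\tau}{j}$ outputs assigned level $j$ for each $j$, such that for all $s\le M/K$ and all $j$:

(i) if the input has $s$ ones, at most $5s2^{-j}$ ones end at levels at least $j$;

(ii) if the input has $s$ zeros, at most $5s2^{-j}$ zeros end at levels at most $\tau-j$.
\end{lemma}

Each use of the lemma costs a factor $O(\tau)$ in the weights. For large $\tau$ this is a small loss per layer, so we can repeat it for as many layers as we need.

The lemma applies only to sparse inputs. We therefore first move most keys close to their ranks and divide the wires into narrow buckets. Misplaced keys are sparse in each bucket, so the lemma confines them to a small set of wires that does not depend on the input. The remaining wires always hold keys from the correct bucket. We use those wires as pivots to put the misplaced keys where they belong.
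\end{proof}

\subsection{Relative and Additive Error}

The two ends of the range of $\beta$ give the most natural special cases.

\begin{cor}\label{cor:ends}
Fix $\epsilon\in(0,1/2]$. Then
$$S(n,\epsilon,0)=(\gamma+o(1))\log n\qquad\text{and}\qquad S(n,0,\epsilon n)=(2+o(1))\log n .$$
Moreover, for each $y>\gamma$ there is $c>0$ such that $S(n,n^{-c},0)\le y\log n$ for $n$ large.
\end{cor}

So an arbitrarily small increase in the leading constant buys polynomially small relative error. Removing the error altogether is more expensive. By the bound of Kahale et al.\ (1995), it takes at least $(0.86-o(1))\log n$ further layers.

\section{Selection}

Theorem~\ref{thm:sort} involves the hardest scale of ranks that the network must resolve. Selection isolates a single scale, and so it traces out the entire curve.

\begin{thrm}\label{thm:select}
Let $t=n^{\alpha+o(1)}$ and $m=n^{\alpha+o(1)}$ for some $\alpha\in[0,1]$. Suppose $(1+\epsilon)t\le m\le n/2$, where $\epsilon=n^{-o(1)}$. Then
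$$T(n,t,m)=(Y(\alpha)+o(1))\log n .$$
\end{thrm}

When $\alpha=0$, a butterfly followed by a small sorting network is already enough. For $\alpha>0$ the optimal depth exceeds that of a butterfly, and we rely on Lemma~\ref{lem:round}.

\begin{table}[h]
\centering
\begin{tabular}{|l|c|c|c|c|c|}
\hline
\textbf{Exponent $x$} & $0$ & $1/4$ & $1/2$ & $\alpha^*$ & $1$\\ \hline
\textbf{Selection, $t=n^{x+o(1)}$} & $1$ & $1.80$ & $2.20$ & $2.41$ & $2$\\ \hline
\textbf{Sorting, $1+\Delta=n^{x+o(1)}$} & $2.41$ & $2.41$ & $2.41$ & $2.41$ & $2$\\ \hline
\end{tabular}
\caption{Optimal depth divided by $\log n$ in Theorems~\ref{thm:sort} and~\ref{thm:select}, to two decimal places.}
\end{table}

Two forces explain the shape of the curve. A larger $t$ means that a wire must lose more comparisons before it can be excluded. It also means that more wires may be kept. The second force dominates beyond $\alpha^*$.

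For small $\alpha$ the theorem also gives the first correction to $\log n$ for exact selection.

\begin{cor}\label{cor:exact}
There is an absolute constant $C$ such that, if $t=n^{\alpha+o(1)}$ with $0<\alpha<1$, then
$$Y(\alpha)-o(1)\le \frac{T(n,t,t)}{\log n}\le Y(\alpha)+C\alpha+o(1).$$
Both $Y(\alpha)$ and $Y(\alpha)+C\alpha$ are $1+\alpha\log(1/\alpha)+O(\alpha)$.
\end{cor}

\section{Conclusion}

Yao's weight argument gives the optimal leading constant for approximate sorting and approximate selection. The reason is that a sparse set of misplaced keys can be confined as quickly as that argument permits. Our networks handle dense sets of misplaced keys only to a small polynomial precision, so the cost of doing so does not enter the leading term. That cost cannot be ignored for exact sorting or exact median selection, and their constants remain open.

\section*{References}
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=1pt}
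\item \textsc{Ajtai, M., J. Koml\'os, and E. Szemer\'edi} (1983): ``Sorting in $c\log n$ parallel steps,'' \emph{Combinatorica}, 3, 1--19.
\item \textsc{Ajtai, M., J. Koml\'os, and E. Szemer\'edi} (1992): ``Halvers and expanders,'' \emph{Proceedings of the 33rd Symposium on Foundations of Computer Science}, 686--692.
\item \textsc{Alekseev, V. E.} (1969): ``Sorting algorithms with minimum memory,'' \emph{Kibernetika}, 5(5), 99--103.
\item \textsc{Chv\'atal, V.} (1992): ``Lecture notes on the new AKS sorting network,'' Technical Report DCS-TR-294, Rutgers University.
\item \textsc{Jimbo, S. and A. Maruoka} (1996): ``A method of constructing selection networks with $O(\log n)$ depth,'' \emph{SIAM Journal on Computing}, 25, 709--739.
\item \textsc{Kahale, N., T. Leighton, Y. Ma, C. G. Plaxton, T. Suel, and E. Szemer\'edi} (1995): ``Lower bounds for sorting networks,'' \emph{Proceedings of the 27th Symposium on Theory of Computing}, 437--446.
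\item \textsc{Knuth, D. E.} (1998): \emph{The Art of Computer Programming, Volume 3: Sorting and Searching}, 2nd ed., Addison-Wesley.
\item \textsc{Leighton, T. and C. G. Plaxton} (1998): ``Hypercubic sorting networks,'' \emph{SIAM Journal on Computing}, 27, 1--47.
\item \textsc{Paterson, M. S.} (1990): ``Improved sorting networks with $O(\log N)$ depth,'' \emph{Algorithmica}, 5, 75--92.
\item \textsc{Pinsker, M. S.} (1973): ``On the complexity of a concentrator,'' \emph{Proceedings of the 7th International Teletraffic Congress}, 318/1--318/4.
\item \textsc{Pippenger, N.} (1991): ``Selection networks,'' \emph{SIAM Journal on Computing}, 20, 878--887.
\item \textsc{Seiferas, J.} (2009): ``Sorting networks of logarithmic depth, further simplified,'' \emph{Algorithmica}, 53, 374--384.
\item \textsc{Yao, A. C.} (1980): ``Bounds on selection networks,'' \emph{SIAM Journal on Computing}, 9, 566--582.
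\end{list}

\appendix

\section{Proof of Theorem~\ref{thm:sort}}\label{app:main}

We collect the lemmas first, and then prove the lower and upper bounds. Call a network \textbf{standard} if $u<v$ for each of its comparators $(u,v)$. A standard comparator never decreases the number of ones in a prefix $[p]$. We use two published facts about networks:
\begin{itemize}
\item There is a constant $C_0$ such that any $k$ keys can be sorted by a standard network of depth at most $C_0\log k$ (Ajtai, Koml\'os, and Szemer\'edi, 1983).
\item For every network there is a standard network of the same depth with the same outputs, up to a fixed permutation of the output wires (Knuth, 1998, Exercise 5.3.4--16).
\end{itemize}

\subsection{Preliminary Lemmas}

For $y>2\alpha$ we have $\partial F/\partial y=1+\log(1-\alpha/y)>0$. So $F(\cdot,\alpha)$ increases from $0$ to $\infty$, and $Y$ is well defined. The Chernoff bound gives
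\begin{equation}\label{eq:chernoff}
B(D,n^\alpha)\le n^{-F(y,\alpha)}\qquad\text{whenever } D\ge y\log n\text{ and } y\ge2\alpha .
\end{equation}

\begin{lemma}\label{lem:curve}
(i) $Y$ is continuous. It increases from $1$ to $\gamma$ on $[0,\alpha^*]$ and decreases from $\gamma$ to $2$ on $[\alpha^*,1]$.

(ii) Let $A\subseteq[0,1]$ be closed and let $y>\max_AY$. There is $\zeta>0$ such that $nB(\lceil y\log n\rceil,t)\le tn^{-\zeta}$ whenever $1\le t\le n$ and $\log_n t$ is within $\zeta$ of $A$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:curve}]
Let $g(c)=1+c-h(c)$ for $c\in[0,1/2]$. This function decreases from $1$ to $g(1/3)=\log(4/3)$ and then increases to $1/2$. Since $g(c)/c=1+(1-h(c))/c$ is decreasing, the map $c\mapsto c/g(c)$ is a continuous increasing bijection onto $[0,1]$. Substitution shows that $Y(c/g(c))=1/g(c)$, which proves (i).

For (ii), compactness gives $\zeta>0$ such that $y>Y(\alpha)$ and $F(y,\alpha)\ge1-\alpha+\zeta$ for all $\alpha\in[0,1]$ within $\zeta$ of $A$. Now apply (\ref{eq:chernoff}).
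\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:round}]
We arrange the wires in pools, starting from a single pool of level $0$. In each layer, the wires of each pool are assigned to the inputs of half as many comparators by an independent, uniformly random bijection. The upper outputs form a new pool of the same level, and the lower outputs form a new pool whose level is one higher. After $\tau$ layers the levels have the required sizes.

Let $G$ be the multigraph whose vertices are the $\tau M/2$ comparators and whose edges are the connections between consecutive layers. Put
$$\xi=\tau^{-2},\qquad A=4^{\tau+3}e\tau,\qquad c=(3A)^{-1/\xi}.$$
We claim that, for some choice of the bijections,
\begin{equation}\label{eq:sparse}
\text{every set of } v\le cM \text{ vertices spans at most } (1+\xi)v \text{ edges.}
\end{equation}
Fix such a set, and reveal one at a time the destinations of the at most $2v$ outputs of its comparators. Since $c\le2^{-\tau-2}$, each lands in the set with conditional probability at most
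$$\frac{2v}{M2^{-\tau}-2v}\le\frac{2^{\tau+2}v}{M}\le1 .$$
So the probability that some set of size $v$ violates (\ref{eq:sparse}) is at most
$$\Bigl(\frac{e\tau M}{v}\Bigr)^{v}4^{v}\Bigl(\frac{2^{\tau+2}v}{M}\Bigr)^{(1+\xi)v}\le\bigl(A(v/M)^{\xi}\bigr)^v\le3^{-v}.$$
The sum over $v\ge1$ is less than one, which proves the claim. Fix such bijections and let $K=\tau/c$.

Suppose the input has $s\le M/K$ ones, and regard them as tokens. A token alone at a comparator takes the upper output. When two tokens meet, they have the same level, and one of them (chosen arbitrarily) loses and takes the lower output. The final level of a token is the number of meetings it loses.

Consider the $s_j$ tokens with final level at least $j$, and let $m_j$ be the number of meetings between two of them. Their paths in $G$ are edge-disjoint. Together the paths have $(\tau-1)s_j$ edges and $\tau s_j-m_j\le cM$ vertices. By (\ref{eq:sparse}),
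$$(\tau-1)s_j\le(1+\xi)(\tau s_j-m_j),\qquad\text{and so}\qquad m_j\le(1+1/\tau)s_j .$$
A token with final level $\ell\ge j$ loses $\ell-j$ meetings held at levels at least $j$, and each of these is counted in $m_j$. Writing $R_j=\sum_{i\ge j}s_i$, we therefore have
$$R_{j+1}\le m_j\le(1+1/\tau)(R_j-R_{j+1}).$$
This gives $R_0=s+R_1\le3s$ and $R_{j+1}\le\frac12\bigl(1+\frac1{2\tau+1}\bigr)R_j$. Hence for $j\le\tau$,
$$s_j\le R_j\le3\sqrt e\,s2^{-j}\le5s2^{-j}.$$
This proves (i). Part (ii) follows from the same property (\ref{eq:sparse}), with the roles of upper and lower outputs exchanged.
\end{proof}

The next lemma iterates Lemma~\ref{lem:round}. We call the resulting network a \textbf{sieve}.

\begin{lemma}\label{lem:sieve}
Fix $\eta>0$ and let $n$ be sufficiently large. For every $M\le n$ and every integer $0\le D\le4\log n$, there is a network of depth $D$ on $M$ wires with the following property. For all real $s,z\ge1$ there is a set $E$ of outputs with
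$$|E|\le sn^\eta+M\cdot B(D,z)$$
such that, on every input with $s'$ ones, where $1\le s'\le s$, fewer than $s'n^\eta/z$ ones end outside $E$. The same network has this property for zeros, with a different set $E$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:sieve}]
Choose $\tau$ with $(5\tau+5)^{4/\tau}\le2^{\eta/2}$. Let $K$ be large enough for Lemma~\ref{lem:round} at all depths up to $\tau$. Divide the $D$ layers into rounds of $\tau$ layers, the last of which may be shorter.

Each wire carries a level $\ell$, initially $0$, and a capacity $\kappa$, initially $\infty$. In each round, group the active wires into classes by the pair $(\ell,\kappa)$. Permanently retire fewer than $2^\tau$ wires from each class, so that the number $M'$ remaining is a multiple of $2^\tau$. If $M'>0$, apply Lemma~\ref{lem:round} to these wires, add the resulting levels to $\ell$, and replace $\kappa$ by $\min(\kappa,2^{\lfloor\log M'\rfloor})$. By induction over rounds, at most $M2^{-D}\binom Dj$ active wires finish at level $j$.

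Given $s$, call a wire protected if it is active and has $\kappa\ge Ks$. A wire that loses protection never regains it. There are $O(\log^3n)$ classes over all rounds. In each of them, fewer than $2^\tau$ wires are retired, and the others can lose protection only if $M'<2Ks$. So at most $sn^\eta$ wires finish unprotected.

Let $\Phi$ be the sum of $2^\ell$ over protected wires holding a one. Initially $\Phi=s'$. A wire that is protected after a round comes from a class that was protected before the round and had $M'\ge Ks$. Lemma~\ref{lem:round}(i) applies to this class, and shows that its contribution to $\Phi$ grows by a factor of at most $5(\tau+1)$. So at the end,
$$\Phi\le s'(5\tau+5)^{1+4(\log n)/\tau}\le s'n^\eta .$$
Let $E$ consist of the unprotected wires and the active wires with $\ell\le\log z$. Then $E$ has the stated size, and each one outside $E$ contributes more than $z$ to $\Phi$. This proves the statement for ones. For zeros, use Lemma~\ref{lem:round}(ii) and replace $\ell$ by the number of elapsed layers minus $\ell$.
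\end{proof}

We also need to place most keys approximately. Here the constant does not matter.

\begin{lemma}\label{lem:near}
There is a constant $C_1$ such that, for every $M$ and every $\delta\in(0,1/2]$, some standard network of depth at most $C_1\log(1/\delta)$ on $M$ wires has the following property. For every $s$, on every input with $s$ ones, at most $\delta M$ ones end outside $[s]$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:near}]
Let $k=\lceil400/\delta^2\rceil$. If $M\le k^3$, sort exactly. Suppose next that $k^3$ divides $M$, and sort disjoint blocks of $k^3$ wires. At most $(k^3+1)^{M/k^3}\le2^{M/k}$ zero-one vectors can result.

Use a uniformly random permutation to divide the wires into groups of size $k$. Fix one of the vectors, with $s$ ones. Let $X_g$ be the number of ones in group $g$, and let $Z=\sum_g|X_g-ks/M|$. Each $X_g$ has mean $ks/M$ and variance at most $k/4$, so $\mathbb EZ\le M/(2\sqrt k)$. A transposition changes $Z$ by at most $2$, so Azuma's inequality gives
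$$\mathbb P\bigl[Z\ge\mathbb EZ+3M/\sqrt k\bigr]\le e^{-9M/(8k)}<2^{-M/k}.$$
Hence some grouping has $Z\le4M/\sqrt k$ for all of the vectors. Sort each of its groups. List the outputs with all group maxima first, then all second-largest keys, and so on. The first $s$ outputs in this list include the top $\lfloor ks/M\rfloor$ outputs of every group. So they miss at most $Z+M/k\le\delta M/4$ ones.

Now make the network standard, and let $A_s$ be the set of wires carrying the first $s$ outputs in the list. A standard network leaves the input with ones on $[s]$ unchanged. So $|A_s\setminus[s]|=|[s]\setminus A_s|\le\delta M/4$, and on every input at most $\delta M/2$ ones end outside $[s]$.

For general $M>k^3$, append fewer than $M$ wires holding zeros to reach a multiple of $k^3$. A standard network never moves a one onto these wires, so we can delete them together with their comparators.
\end{proof}

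The last lemma places most keys well at every scale of ranks. Its timing matters, because wires with large indices will need the deepest sieves and must be released first.

\begin{lemma}\label{lem:rough}
There is a constant $C_2$ with the following property. Let $\lambda=1/I$ for an integer $I\ge2$. For all sufficiently small $\eta>0$ and then all sufficiently large $n$, there is a network on $n$ wires such that:

(i) for every $t$ and every input, at most $tn^{-10\eta}$ of the $t$ largest keys end outside $[t]$;

(ii) no comparator uses wire $p$ after layer $\log(n/p)+C_2\lambda\log n$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:rough}]
Let $n_i=\lceil n^{1-i\lambda}\rceil$ for $0\le i<I$, and let $n_i=0$ for $i\ge I$. Put $d=\lceil(\lambda+\lambda^2)\log n\rceil$. Take $\eta<\lambda/24$ small enough that $F(\lambda+\lambda^2,12\eta)\ge\lambda+\lambda^2/2$.

We first construct sets of wires $P_0\supset P_1\supset\cdots\supset P_{I-1}$ with $|P_i|=n_i$. In step $i$, for $0\le i\le I-2$, we apply a sieve to $P_i$ in layers $id+1,\ldots,(i+1)d$. Take $s=n_{i+1}n^{-\lambda}\ge1$ and $z=n^{12\eta}$ in Lemma~\ref{lem:sieve}. By (\ref{eq:chernoff}),
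$$|E|\le n_{i+1}n^{\eta-\lambda}+n_in^{-\lambda-\lambda^2/2}\le n_{i+1},$$
so we can choose $P_{i+1}\supseteq E$. If the input has $t\le n_{i+1}n^{-\lambda}$ ones, then step $i$ leaves at most $tn^{-11\eta}$ ones in $P_i\setminus P_{i+1}$. Number the wires so that $P_i=[n_i]$ for all $i$.

Next, for each $0\le i<I$, apply Lemma~\ref{lem:near} with $\delta=n^{-3\lambda}$ to the window $W_i=[n_i]\setminus[n_{i+3}]$. This takes at most $d'=\lceil3C_1\lambda\log n\rceil$ layers. We start it after layer
$$(i+3)d+(i\bmod3)(2d+d').$$
By then every sieve that uses a wire of $W_i$ has finished. Two overlapping windows have indices differing by one or two, and the one with the smaller residue finishes before the other starts. So the schedule is valid, and it has the same effect as running all the sieves before all the windows.

A wire $p$ with $n_{i+1}<p\le n_i$ is not used after layer $(i+7)d+3d'$. Since $i\lambda\le1$ and $i\lambda\log n\le\log(n/p)+1$, this proves (ii).

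For (i), consider an input with $t$ ones. Let $i$ be the largest index with $n_i\ge tn^\lambda$, or let $i=0$ if there is none. Then $n^{1-(i+1)\lambda}\le tn^\lambda$, and therefore
$$n_i\le2tn^{2\lambda}\qquad\text{and}\qquad n_{i+3}\le2tn^{-\lambda}.$$
The sieves leave at most $Itn^{-11\eta}$ ones outside $[n_i]$. The window networks are standard, so this is still true when $W_i$ is processed. That window holds at most $t$ ones, and afterwards at most $n^{-3\lambda}n_i$ of them lie outside $[n_{i+3}+t]$. So the number of ones outside $[t]$ is then at most
$$Itn^{-11\eta}+n^{-3\lambda}n_i+n_{i+3}\le Itn^{-11\eta}+4tn^{-\lambda}\le tn^{-10\eta}.$$
Later windows cannot increase this number.
\end{proof}

\subsection{Lower Bound}\label{app:lower}

The first inequality below is due to Yao (1980). We include a proof for completeness.

\begin{lemma}\label{lem:yao}
For every network of depth $D$, every $t\ge1$, and every $\theta\in(0,1]$,
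$$N(t)\ge\frac{nB(D,t)}{1+\log t}\qquad\text{and}\qquad (n-N(t))\,t^\theta\le n\Bigl(\frac{1+2^\theta}{2}\Bigr)^D .$$
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:yao}]
Label each input $0$. If a comparator has input labels $a\le b$, label its upper output $a$ and its lower output $b+1$. A wire with label $\ell$ has weight at most $2^\ell$.

Let $J=\lfloor\log t\rfloor$ and $g_0(x)=\max(J+1-x,0)$, and define $g_{i+1}(x)=\frac12(g_i(x)+g_i(x+1))$. Each $g_i$ is convex and non-increasing. So $g_i(a)\ge g_{i+1}(a)$, and for $a\le b$,
$$g_i(a)+g_i(b+1)\ge g_{i+1}(a)+g_{i+1}(b).$$
Working backward through the layers, the sum of $g_0$ over the final labels is at least $ng_D(0)\ge nB(D,t)$. That sum is at most $(J+1)N(t)$, which proves the first inequality.

For the second, we claim that for $0\le a\le b$,
$$a^\theta+(a+b)^\theta\le\frac{1+2^\theta}{2}\,(a^\theta+b^\theta).$$
Scale so that $b=1$ and put $x=a^\theta\in[0,1]$. The left side is convex in $x$ and the right side is affine, so it suffices to check $x=0$ and $x=1$, where the claim holds. Each layer therefore multiplies $\sum_vw(v)^\theta$ by at most $(1+2^\theta)/2$. The sum starts at $n$ and finishes at no less than $(n-N(t))t^\theta$.
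\end{proof}

We now show that any sequence of networks with
\begin{equation}\label{eq:profile}
N(t)\le\min\bigl(n^{\alpha+o(1)},\,3n/4\bigr)\qquad\text{for some } t=n^{\alpha+o(1)}
\end{equation}
has depth at least $(Y(\alpha)-o(1))\log n$.

\textbf{Case $\alpha<1$:} Here $Y(\alpha)>2\alpha$. Fix $y$ strictly between these values, and suppose the depth is at most $D=\lfloor y\log n\rfloor$ for infinitely many $n$. After adding empty layers, Lemma~\ref{lem:yao} and Stirling's formula give
$$N(t)\ge\frac{n2^{-D}}{1+\log t}\binom{D}{\lfloor\log t\rfloor}=n^{1-F(y,\alpha)+o(1)}.$$
Since $1-F(y,\alpha)>\alpha$, this contradicts (\ref{eq:profile}).

\textbf{Case $\alpha=1$:} Since $n-N(t)\ge n/4$, the depth is at least $(\theta\log t-2)/\log\frac{1+2^\theta}{2}$. Let $n\to\infty$ and then $\theta\to0$. The ratio of this bound to $\log n$ tends to $2=Y(1)$.

A network that $(\epsilon,\Delta)$-sorts has $N(t)\le2t+\Delta$. If $\beta<1$, then (\ref{eq:profile}) holds with $\alpha=\max(\beta,\alpha^*)$ and $t=\lceil n^\alpha\rceil$. If $\beta=1$, it holds with $\alpha=1$ and $t=\lfloor n/8\rfloor$. This proves the lower bound in Theorem~\ref{thm:sort}.

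\subsection{Upper Bound}\label{app:upper}

The network has three stages.
\begin{enumerate}
\item Lemma~\ref{lem:rough} moves all but a small fraction of the keys into their correct buckets.
\item A sieve in each bucket confines the other keys to a few known wires.
\item Each of those wires is sorted together with pivots from the buckets to which its key might belong.
\end{enumerate}

Fix $y$ with $\max_{[\beta,1]}Y<y<3$, and let $\zeta$ be given by Lemma~\ref{lem:curve}(ii) with $A=[\beta,1]$. Fix $\lambda=1/I$, and then take $\eta\le\min(\lambda,\zeta)/24$ small enough for Lemma~\ref{lem:rough}. If $\beta>0$, we also require $\eta<\beta/2$. Throughout, $n$ is large. Put
$$D=\lceil y\log n\rceil,\qquad \nu=n^{-\eta},\qquad p_0=\lceil\max(n^{\beta-\eta},n^\eta)\rceil\le n/2 .$$
Call an integer $t\le n$ \textbf{good} if $nB(D,t)\le tn^{-9\eta}$. Every integer from $p_0$ to $n$ is good.

\textbf{Buckets:} Iterate $p\mapsto\lceil(1+\nu)p\rceil$ from $p_0$. Stop at the last term that does not exceed $n$, and replace that term by $n$. This gives $p_0<p_1<\cdots<p_Q=n$, where $Q+2\le n^{2\eta}$ and
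\begin{equation}\label{eq:buckets}
(1+\nu)p_{b-1}\le p_b\le(1+3\nu)p_{b-1}+3\qquad\text{for }1\le b\le Q .
\end{equation}
Set $p_{-2}=p_{-1}=0$ and $p_{Q+1}=n$. For $0\le b\le Q$, \textbf{bucket} $b$ is the set of wires in $(p_{b-1},p_b]$. A key has \textbf{grade} $b$ if its rank lies in this interval.

Run the network of Lemma~\ref{lem:rough}, omitting all layers after $\log(n/p_0)+C_2\lambda\log n$. The omitted comparators use only wires in $[p_0]$, so Lemma~\ref{lem:rough}(i) still holds for $t\ge p_0$. By (\ref{eq:buckets}) we have $p_b\le8p_{b-1}$ for $b\ge1$. So every bucket $b$ is free after layer $\log(n/p_b)+3+C_2\lambda\log n$.

\textbf{Sieves:} As soon as bucket $b$ is free, apply to it a sieve of depth $D_b=D-\lfloor\log(n/p_b)\rfloor$. All sieves finish by layer $D+4+C_2\lambda\log n$. Since $0\le D_b\le D$ and $p_b2^{-D_b}\le n2^{-D}$,
\begin{equation}\label{eq:shift}
p_b\,B(D_b,t)\le n\,B(D,t)\qquad\text{for all } t\ge1 .
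\end{equation}
We claim that after the sieves, for every good $t\ge p_0$:
\begin{itemize}
\item[(a)] if $t\le p_{b-1}$, at most $2tn^{-9\eta}$ wires of bucket $b$ can hold a key of rank at most $t$;
\item[(b)] if $t=p_b$, at most $2tn^{-9\eta}$ wires of bucket $b$ can hold a key of rank greater than $t$.
\end{itemize}
Here a wire can hold a rank if it does so on some input. To prove the claim, replace the $t$ largest keys by ones and let $s=tn^{-10\eta}$. The first stage leaves at most $s$ ones outside $[t]$, and hence at most $s$ zeros inside $[t]$. So the bucket receives at most $s$ ones in case (a), and at most $s$ zeros in case (b). If $s<1$ there are none. Otherwise apply Lemma~\ref{lem:sieve} with $z=t$. As $sn^\eta/t<1$, all of them end in $E$. By (\ref{eq:shift}),
$$|E|\le tn^{-9\eta}+nB(D,t)\le2tn^{-9\eta}.$$

\textbf{Insertion:} Call a wire of bucket $b$ \textbf{clean} if it now holds a key of grade $b$ on every input, and \textbf{dirty} otherwise. The \textbf{type} of a dirty wire is the least grade it can hold.

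Fix $a\in\{0,\ldots,Q\}$. By (a) and (b), each bucket $b\le a$ has at most $4p_an^{-9\eta}$ dirty wires. By (a), each bucket $b>a$ has at most $2p_an^{-9\eta}$ dirty wires of type at most $a$. So there are at most $4p_an^{-7\eta}$ dirty wires of type at most $a$ in all. Bucket $a$ has at least $p_an^{-\eta}/2$ wires, so its clean wires outnumber them.

We can therefore form disjoint columns, one for each dirty wire. The column of a dirty wire of type $a$ consists of that wire and one clean wire from each of the buckets $a,a+1,\ldots,Q$. Sort all columns in parallel, which takes at most $2C_0\eta\log n$ layers. If the dirty wire held a key of grade $c$, then $c\ge a$, and the sorted column has grades
$$a,\ a+1,\ \ldots,\ c,\ c,\ c+1,\ \ldots,\ Q .$$
Give its outputs the labels $a,a+1,\ldots,Q+1$ in order. Give each unused clean wire of bucket $b$ the label $b$. The labels do not depend on the input, and a wire with label $b$ always holds a key of grade $b-1$ or $b$.

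Renumber the wires in increasing order of label. Wires with label at most $b$ hold ranks at most $p_b$, so there are at most $p_b$ of them. The $p_{b-2}$ largest keys lie on wires with label less than $b$. So a wire with label $b$ has its index $p$, and the rank $r$ of its key, in the same interval $(p_{b-2},p_b]$.

Since $\nu p_0\ge1$, inequality (\ref{eq:buckets}) gives $p_b\le(1+6\nu)p_{b-1}$ for $b\ge1$. Hence $|p-r|\le13\nu r$ for labels $b\ge2$, and $|p-r|\le p_1\le2p_0$ for labels $0$ and $1$. We have $13\nu\le\epsilon$. If $\beta>0$, then also $2p_0\le\Delta$, and so the network $(\epsilon,\Delta)$-sorts.

If $\beta=0$, we finally sort the wires $[p_2]$, which takes at most $2C_0\eta\log n$ layers. These wires contain the $p_1$ largest keys, which are now placed exactly. Every other key on them came from a wire with label at most $3$, so its rank and its new position both lie in $(p_1,p_3]$. Wires outside $[p_2]$ have label at least $3$ and are unchanged. So the network $(13\nu,0)$-sorts.

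In both cases the depth is at most $(y+(C_2+4C_0)\lambda)\log n+O(1)$. We can take $y$ arbitrarily close to $\max_{[\beta,1]}Y$ and $\lambda$ arbitrarily small, so Theorem~\ref{thm:sort} follows. \qed

\section{Remaining Proofs}

\begin{proof}[Proof of Corollary~\ref{cor:ends}]
The first formula is Theorem~\ref{thm:sort} with $\beta=0$. The second follows from the case $\beta=1$, because
$$S(n,\epsilon,\epsilon n)\le S(n,0,\epsilon n)\le S(n,\epsilon/2,\epsilon n/2).$$
For the last statement, the construction in Appendix~\ref{app:upper} with $\beta=0$ has relative error $13n^{-\eta}$, where $\eta>0$ depends only on the desired leading constant. Take $c=\eta/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:select}]
A network that $(t,m)$-selects satisfies (\ref{eq:profile}), which gives the lower bound.

For the upper bound, fix $y$ with $Y(\alpha)<y<3$, and let $\zeta$ be given by Lemma~\ref{lem:curve}(ii) with $A=\{\alpha\}$. Choose $\lambda$ and $\eta$ as in Appendix~\ref{app:upper}. Then $t$ is good for $n$ large. Run the first two stages of that construction with $p_0=t$. Their analysis requires only that $1\le p_0\le n/2$. By (a), each of the buckets $1,\ldots,Q$ has at most $2tn^{-9\eta}$ wires that can hold a rank at most $t$. Therefore
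$$N(t)\le t+2Qtn^{-9\eta}\le(1+2n^{-7\eta})t\le m .$$
The depth is at most $(y+C_2\lambda)\log n+O(1)$. Let $y\to Y(\alpha)$ and $\lambda\to0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:exact}]
An exact selection network also $(t,2t)$-selects. Conversely, sorting the first $2t$ wires after a $(t,2t)$-selection network selects exactly. So
$$T(n,t,2t)\le T(n,t,t)\le T(n,t,2t)+C_0\log(2t),$$
and Theorem~\ref{thm:select} gives the bounds with $C=C_0$. Finally, $Y=Y(\alpha)$ satisfies $Y=1-\alpha+Yh(\alpha/Y)$. Since $1\le Y<3$, we have $Yh(\alpha/Y)=\alpha\log(1/\alpha)+O(\alpha)$.
\end{proof}

\end{document}
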